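\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\mcut}{\textsc{Max-Cut}}
\newcommand{\mdcut}{\textsc{Max-DiCut}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\lp}{\mathsf{lp}}
\newcommand{\aLP}{\alpha_{\mathrm{LP}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\no}{\mathrm{no}}
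\newcommand{\eps}{\epsilon}

\title{Quantum Streaming Algorithms for Maximum Directed Cut\\ and Every Other CSP: The Multi-Pass Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A streaming algorithm for a \emph{constraint satisfaction problem} (CSP) reads a list of constraints and estimates the largest fraction of them that can be satisfied together. With one pass over the list, quantum memory can be exponentially more efficient than classical memory: Kallaugher, Parekh, and Voronova proved this for \emph{maximum directed cut} ($\mdcut$) by simulating oblivious algorithms. With two or more passes, no polynomial quantum lower bound was known to us, even for $\mcut$.

We determine, for every CSP, the best approximation ratio achievable with polylogarithmically many passes and qubits. It is the integrality ratio $\aLP$ of the basic linear program, which classical algorithms are known to approach with $O(1)$ passes and $O(\log n)$ bits. Specifically, every $p$-pass, $S$-qubit algorithm with ratio $\aLP+\eps$ has $pS=\Omega((n/\log n)^{1/3})$. For $\mdcut$ and $\mcut$, the threshold is $1/2$. The same bound holds, up to a logarithmic factor, for quantum query algorithms, where the exponent $1/3$ is optimal. For problems such as \textsc{Max-3Sat}, beating the trivial ratio requires $pS=\Omega(n)$. The proof combines the polynomial method with Shearer's extremal distribution for the Lov\'asz local lemma.
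\end{abstract}

\section{Introduction}

This paper asks how well a quantum computer with little memory can approximate a constraint satisfaction problem when it may read its input many times. We begin informally. Precise definitions are in \S\ref{sec:prelim}.

\subsection{Background: Directed cuts, quantum memory, and the basic LP}

A CSP is specified by a finite family $\cF$ of predicates. An instance $\cI$ is a list of constraints on $n$ variables, and its \emph{value} $\val_\cI$ is the largest fraction of constraints satisfied by one assignment. The predicate $x\wedge\neg y$ gives $\mdcut$, and $x\oplus y$ gives $\mcut$. An \emph{$\alpha$-approximation} outputs a number in $[\alpha\cdot\val_\cI,\val_\cI]$ with probability at least $2/3$. A \emph{$p$-pass streaming algorithm} sees the list $p$ times, in a fixed adversarial order.

For $\mdcut$, one classical pass and $O(\log n)$ bits give any ratio below $4/9$, and any ratio above $4/9$ needs $\Omega(\sqrt n)$ bits \cite{CGV20}. The \emph{oblivious algorithms} of Feige and Jozeph \cite{FJ15}, which round each vertex according to its in- and out-degree, do better than $4/9$. They can be simulated with very few qubits:

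\begin{theorem}[Prior quantum upper bound, \cite{KPV24}]\label{thm:kpv}
There is a one-pass quantum $0.4844$-approximation for $\mdcut$ that uses $\operatorname{polylog} n$ qubits.
\end{theorem}

Hwang, Singer, and Velusamy \cite{HSV24} raised this ratio to $0.485$ by finding a better oblivious algorithm. They also showed that no oblivious algorithm exceeds $0.4955$. Wang and Yang \cite{WY26} recently found an exponential one-pass quantum advantage for \textsc{Max-$k$Sat} as well.

For classical algorithms with several passes, the answer is now known for every CSP. Let $\lp_\cI\ge\val_\cI$ be the value of the \emph{basic linear program} (LP) of $\cI$, and put $\aLP(\cF):=\inf_\cI\val_\cI/\lp_\cI$. This ratio is $1/2$ for both $\mdcut$ and $\mcut$ \cite{FMW26a}. Fei, Minzer, and Wang, extending their result for $\mcut$ \cite{FMW25} and using ideas from \cite{Yos11,SSSV25}, proved the following.

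\begin{theorem}[Prior classical dichotomy, \cite{FMW26a,FMW26b}]\label{thm:fmw}
Fix $\cF$ and $\eps>0$. On instances with polynomially many constraints, there is a classical $(\aLP(\cF)-\eps)$-approximation with $O(1)$ passes and $O(\log n)$ bits. Every classical $(\aLP(\cF)+\eps)$-approximation with $p$ passes and $S$ bits has $pS=\Omega(\sqrt n)$.
\end{theorem}

To our knowledge, the existing quantum lower bounds for these problems all concern a single pass. The main one, due to Kallaugher and Parekh, extends the classical bound of \cite{KK19}. See \cite{WY26} for an analogue for \textsc{Max-$k$Sat}.

\begin{theorem}[Prior quantum lower bound, \cite{KP22}]\label{thm:kp}
For every $\eps>0$, a one-pass quantum $(1/2+\eps)$-approximation for $\mcut$ needs $\Omega(n)$ qubits.
\end{theorem}

The proof of Theorem~\ref{thm:kp} needs each part of the stream to be unseen when it arrives. The proof of Theorem~\ref{thm:fmw} conditions on the transcript of a classical protocol. Neither applies to a quantum algorithm with two passes, and Theorem~\ref{thm:kpv} shows that classical lower bounds for CSPs can fail by an exponential margin. This leaves the following question.

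\begin{question}
Which approximation ratios can quantum streaming algorithms achieve with few qubits and several passes? Can they beat $1/2$ for $\mdcut$ or $\mcut$, or beat the basic LP for any CSP?
\end{question}

\subsection{Results}

We show that every integrality gap of the basic LP is hard for quantum streaming algorithms. Throughout, hidden constants may depend on $\cF$, $\cI$, and $\eps$, but not on $n$, $p$, or $S$.

\begin{theorem}[New lower bound for every CSP]\label{thm:main}
Let $\cI$ be an instance with $s:=\val_\cI<c:=\lp_\cI$, and let $0<\eps<(c-s)/2$. Every $p$-pass, $S$-qubit algorithm that distinguishes $n$-variable instances of value at least $c-\eps$ from those of value at most $s+\eps$ has
\[ pS=\Omega\big((n/\log n)^{1/3}\big). \]
This holds even if every variable occurs in $O(1)$ constraints. If $c=1$, it holds with $c-\eps$ replaced by $1$.
\end{theorem}

Together with the algorithm in Theorem~\ref{thm:fmw}, this answers the question.

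\begin{corollary}[Quantum dichotomy]\label{cor:dichotomy}
For every $\cF$ and $\eps>0$, a quantum $(\aLP(\cF)+\eps)$-approximation with $p$ passes and $S$ qubits has $pS=\Omega((n/\log n)^{1/3})$. Hence the supremum of the ratios achievable with $pS\le n^{0.33}$ is exactly $\aLP(\cF)$. For $\mdcut$ and $\mcut$, it is $1/2$.
\end{corollary}

The proof uses only one algebraic property of the algorithm's acceptance probability. Query algorithms have this property too, so we also get a quantum version of Yoshida's query lower bound \cite{Yos11}.

\begin{theorem}[Lower bound for quantum queries]\label{thm:query}
For a suitable constant degree bound, the problem in Theorem~\ref{thm:main} needs $\Omega(n^{1/3}/\log^{4/3}n)$ quantum queries, where a query to a variable returns the constraints that contain it. The same bound holds for testing bipartiteness of bounded-degree graphs, for suitable constant degree and distance parameters.
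\end{theorem}

Ambainis, Childs, and Liu \cite{ACL11} test bipartiteness with $\widetilde O(n^{1/3})$ quantum queries, so the exponent in Theorem~\ref{thm:query} is optimal. They left the lower bound open. The query bound for bipartiteness alone is an easier statement than Theorem~\ref{thm:main}, and we make no claim of priority for it.

For some gap instances we obtain a linear bound. This is the quantum counterpart of a classical theorem in \cite{FMW26b}, which in turn lifts a query bound of \cite{BOT02}.

\begin{theorem}[Linear lower bound for pairwise independent solutions]\label{thm:linear}
In Theorem~\ref{thm:main}, suppose that the LP of $\cI$ has an optimal solution in which every local distribution has pairwise independent coordinates. Then $pS=\Omega(n)$. In particular, this bound holds for $(7/8+\eps)$-approximating \textsc{Max-E3Sat} and for $(1/2+\eps)$-approximating \textsc{Max-E3Lin}.
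\end{theorem}

Theorem~\ref{thm:linear} is tight up to a logarithmic factor, since one classical pass can store a random sample of $O(n)$ constraints.

We do not match the classical exponent $1/2$ of Theorem~\ref{thm:fmw}. The algorithm of \cite{ACL11} gives a quantum protocol with $\widetilde O(n^{1/3})$ qubits of communication for our hard $\mcut$ instances. So an argument that uses only the total communication cannot raise our exponent. Whether quantum streaming algorithms need $pS=\widetilde\Omega(\sqrt n)$ remains open. We also do not treat randomly ordered streams.

\subsection{Motivations}

\paragraph{The reach of quantum advantage.} One reason given in \cite{HSV24} for optimizing oblivious algorithms is that their ratios carry over to several streaming models, including a two-pass model and a quantum model. It is natural to ask what the true limits of such models are, and whether combining their resources helps. Table~\ref{tab:models} summarizes the situation for $\mdcut$. Corollary~\ref{cor:dichotomy} shows that, for every CSP, a ratio achieved with polylogarithmically many passes and qubits is also achieved classically, up to $\eps$, with $O(1)$ passes and $O(\log n)$ bits. So an exponential advantage like that of Theorem~\ref{thm:kpv} can always be removed by giving the classical algorithm constantly many passes.

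\begin{table}[h]
\centering
\begin{tabular}{ccccc}
\textbf{Setting} & \textbf{Passes} & \textbf{Ratio} & \textbf{Space} & \textbf{Source}\\ \hline
Classical & $1$ & $4/9+\eps$ & $\Omega(\sqrt n)$ & \cite{CGV20}\\
Quantum & $1$ & $0.485$ & $\operatorname{polylog}n$ & \cite{KPV24,HSV24}\\
Classical & $O(1)$ & $1/2-\eps$ & $O(\log n)$ & \cite{FMW26a}\\
Classical & $p$ & $1/2+\eps$ & $\Omega(\sqrt n/p)$ & \cite{FMW26b}\\
Quantum & $1$ & $1/2+\eps$ & $\Omega(n)$ & \cite{KP22}\\
Quantum & $p$ & $1/2+\eps$ & $\widetilde\Omega(n^{1/3}/p)$ & Corollary~\ref{cor:dichotomy}
\end{tabular}
\caption{Space bounds for approximating $\mdcut$ in adversarially ordered streams.}\label{tab:models}
\end{table}

\paragraph{A shorter route to the classical bound.} The papers \cite{FMW25,FMW26a} proved the classical bound $pS=\Omega(n^{1/3})$ by decomposing protocols into structured rectangles and analyzing their discrepancy. Our argument needs no such decomposition. Applied to classical algorithms, it gives a short proof of that bound up to a factor of $(\log n)^{1/3}$.

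\subsection{Structure of the rest of the paper}

\S\ref{sec:prelim} defines the models and recalls two facts about product spaces. \S\ref{sec:hard} constructs the hard distributions. \S\ref{sec:lb} explains the method and its sources, and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:dichotomy}. Theorems~\ref{thm:query} and~\ref{thm:linear} are proved in \S\ref{sec:query} and \S\ref{sec:linear}.

\section{Preliminaries}\label{sec:prelim}

\subsection{CSPs and the basic LP}

Fix a finite alphabet $\Sigma$, an arity $k\ge2$, and a family $\cF$ of predicates $\Sigma^k\to\{0,1\}$. A \emph{constraint} $C$ applies a predicate $f_C\in\cF$ to a tuple $(v_1,\dots,v_k)$ of distinct variables. Constraints may be repeated.

\begin{definition}[Basic LP]
A \emph{solution} for an instance $\cI$ consists of a distribution $\mu_v$ on $\Sigma$ for each variable $v$, and a \emph{local distribution} $\nu_C$ on $\Sigma^k$ for each constraint $C$. If $C$ has variables $(v_1,\dots,v_k)$, then the $j$-th marginal of $\nu_C$ must be $\mu_{v_j}$. The value of the solution is the average over $C$ of $\E_{\nu_C}f_C$, and $\lp_\cI$ is the largest value of a solution.
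\end{definition}

\subsection{Quantum streaming and the product norm}

\begin{definition}[Quantum streaming]
A \emph{$p$-pass, $S$-qubit algorithm} has a memory of $S\ge1$ qubits. When a constraint arrives, it applies to the memory an arbitrary quantum channel, which may depend on $n$, the pass number, and the constraint. It may apply a further channel after each pass, and it ends with a measurement. All of these operations may depend on a random string that is not charged to the memory. A distinguishing algorithm must be correct with probability at least $2/3$.
\end{definition}

\begin{definition}[Product norm]
Let $Y_1,\dots,Y_K$ be finite sets. A \emph{product function} on $Y_1\times\dots\times Y_K$ has the form $\prod_if_i(y_i)$, where $f_i:Y_i\to\mathbb C$ and $|f_i|\le1$. For a function $P$ on this set, $\|P\|_\otimes$ is the infimum of $\sum_t|\lambda_t|$ over all ways of writing $P=\sum_t\lambda_tF_t$ with product functions $F_t$.
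\end{definition}

The next lemma is a form of the standard Yao--Kremer expansion of quantum protocols \cite{Yao93,Kre95}.

\begin{lemma}\label{lem:norm}
Suppose that a stream consists of $K$ segments, the $i$-th of which is determined by $y_i\in Y_i$. The acceptance probability $P(y_1,\dots,y_K)$ of a $p$-pass, $S$-qubit algorithm satisfies $\|P\|_\otimes\le4^{S(pK+1)}$.
\end{lemma}

\begin{proof}
By convexity we may fix the random string. Then $P$ is obtained by applying $pK$ channels to an initial state and measuring, and each channel depends on only one $y_i$. Write the state, the channels, and the accepting measurement operator in the basis of the $4^S$ matrix units $|u\rangle\langle v|$. All coefficients have modulus at most $1$; for the channels this holds because they do not increase the trace norm. Expanding the matrix product writes $P$ as a sum of $4^{S(pK+1)}$ product functions.
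\end{proof}

\subsection{Functions of independent random variables}

Let $z=(z_u)_{u\in W}$ be independent random variables with finite ranges, and let $z_R$ be the restriction of $z$ to $R\subseteq W$. For a complex function $g(z)$, put
\begin{equation}\label{eq:es}
g^{=R}:=\sum_{R'\subseteq R}(-1)^{|R\setminus R'|}\,\E[g\mid z_{R'}],\qquad
g^{\le d}:=\sum_{|R|\le d}g^{=R},\qquad g^{>d}:=g-g^{\le d}.
\end{equation}
This is the Efron--Stein decomposition \cite[Ch.~8]{OD14}. The functions $g^{=R}$ are orthogonal and sum to $g$. Averaging $g^{=R}$ over any one coordinate in $R$ gives $0$. If $g$ depends only on $z_U$, then $g^{=R}=0$ unless $R\subseteq U$.

Suppose that $|W|\le n$, where $n\geq3$, and that every possible value of each $z_u$ has probability at least $n^{-2}$. The expression for $g^{\le d}$ in \eqref{eq:es} has at most $(2n+2)^d\le n^{2d}$ terms, each of modulus at most $n^{2d}\|g\|_1$. Thus
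\begin{equation}\label{eq:crude}
\|g^{\le d}\|_\infty\le n^{4d}\|g\|_1.
\end{equation}
We also use a bound that does not depend on the product space.

\begin{theorem}[{Bourgain \cite{Bou80}; see \cite[Thm.~10.39]{OD14}}]\label{thm:bourgain}
For every real $r>1$ there is $\Gamma_r\geq1$ such that $\|g^{\le d}\|_r\le\Gamma_r^d\|g\|_r$ for every $d\ge1$ and every function $g$ on a finite product probability space.
\end{theorem}

The cited statement is for real functions of identically distributed coordinates. For the version above, give each coordinate the product of all the marginals, and treat real and imaginary parts separately. Using \eqref{eq:crude} in place of Theorem~\ref{thm:bourgain} would cost only polylogarithmic factors in our results.

\section{A family of hard distributions}\label{sec:hard}

\subsection{Random matchings with prescribed moments}

Let $E$ be a family of $k$-element subsets of a finite set $W$, called \emph{edges}, with weights $w_e\ge0$. A \emph{matching} is a set of disjoint edges. For a matching $L$, write $w(L):=\prod_{e\in L}w_e$. Define a signed measure on matchings by
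\[ \sigma_w(M):=\sum_{\text{matchings }L\supseteq M}(-1)^{|L\setminus M|}\,w(L). \]
By M\"obius inversion, $\sigma_w$ is the unique signed measure with
\begin{equation}\label{eq:moments}
\sum_{M\supseteq L}\sigma_w(M)=w(L)\qquad\text{for every matching }L.
\end{equation}
Taking $L=\emptyset$ shows that its total mass is $1$. This is Shearer's measure from the theory of the local lemma \cite{She85,SS05}. We include proofs of the properties that we need.

\begin{lemma}\label{lem:shearer}
\begin{enumerate}
\item We have $\sum_M|\sigma_w(M)|\le\sum_L2^{|L|}w(L)$.
\item If $W$ is partitioned so that each edge of positive weight lies inside one part, then $\sigma_w$ is the product of the measures of the parts.
\item If $\sum_{e\ni u}w_e\le2^{-k}$ for every vertex $u$, then $\sigma_w$ is a probability distribution.
\item Suppose that $\sigma_w$ is a probability distribution, and let $M\sim\sigma_w$. For $E'\subseteq E$, put $X=|M\cap E'|$ and $\lambda=\sum_{e\in E'}w_e$. Then $\E X=\lambda$, $\operatorname{Var}X\le\lambda$, and $\E(1+t)^X\le e^{t\lambda}$ for $t\ge0$.
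\end{enumerate}
\end{lemma}

\begin{proof}
Items 1 and 2 follow from the definition. For item 3, let $Z(U):=\sum_L(-1)^{|L|}w(L)$, summed over the matchings inside $U\subseteq W$. Then $\sigma_w(M)=w(M)Z(U_M)$, where $U_M$ is the set of vertices not covered by $M$. We have $Z(\emptyset)=1$, and we show by induction on $|U|$ that $Z(U)\ge\frac12Z(U\setminus\{u\})>0$ for all $u\in U$. If $u\in e\subseteq U$, then $k-1$ applications of the induction hypothesis give $Z(U\setminus e)\le2^{k-1}Z(U\setminus\{u\})$. Hence
\[ Z(U)=Z(U\setminus\{u\})-\sum_{e:\,u\in e\subseteq U}w_eZ(U\setminus e)\ge(1-2^{-k}2^{k-1})Z(U\setminus\{u\}). \]
For item 4, \eqref{eq:moments} gives $\E\binom Xj\le\lambda^j/j!$ for all $j$, with equality for $j=1$. All three claims follow.
\end{proof}

\subsection{The construction}\label{sec:construction}

Fix $\cI$, $c$, $s$, and $\eps$ as in Theorem~\ref{thm:main}. Let $V$ and $\cC$ be the variables and constraints of $\cI$, and fix an optimal LP solution. For a constraint $C$ on $(v_1,\dots,v_k)$, define the density
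\[ r_C(\xi):=\frac{\nu_C(\xi)}{\mu_{v_1}(\xi_1)\cdots\mu_{v_k}(\xi_k)} \]
on the support of $\mu_{v_1}\times\dots\times\mu_{v_k}$. Under this product distribution, the conditional expectation of $r_C$ given any single coordinate is $1$. This is the only place where the LP constraints enter. Let $B\ge1$ bound all the $r_C$, and set
\[ \gamma:=\frac1{B(12k)^k}. \]

Let $N:=\lfloor n/|V|\rfloor$ and $W:=V\times[N]$. The vertices in $W$ are the variables of the new instance, and any remaining variables are unused. We call $\{v\}\times[N]$ the \emph{cloud} of $v$. There are $K:=T|\cC|$ \emph{players}, $T$ for each constraint of $\cI$, where $T$ is a constant chosen in Lemma~\ref{lem:values}. Suppose that player $i$ belongs to the constraint $C=C(i)$. Let $W_i$ be the union of the $k$ clouds of the variables of $C$. Let $E_i$ consist of the $N^k$ edges with one vertex in each of these clouds. An edge $e\in E_i$ stands for the constraint that applies $f_C$ to the vertices of $e$, in the order given by $C$.

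Player $i$ receives a matching $M_i\subseteq E_i$. The stream lists $M_1,\dots,M_K$, each in a fixed order, so every variable occurs in at most $K$ constraints.

The distribution of the matchings depends on an integer $a\in[N]$. Each vertex $u$ gets an independent \emph{hidden state} $z_u=(h_u,x_u)$. Here $h_u$ is uniform in $[a]$ and, independently, $x_u\sim\mu_v$, where $v$ is the variable whose cloud contains $u$. The $a$ level sets of $h$ are called \emph{pieces}. For $e\in E_i$, define
\begin{equation}\label{eq:weights}
\rho_{i,e}(z):=a^{k-1}\,\one[h\text{ is constant on }e]\cdot r_{C(i)}(x_e),\qquad
w_{i,e}(z):=\gamma N^{1-k}\rho_{i,e}(z).
\end{equation}
These are the weights in the \emph{yes} case. In the \emph{no} case, we replace every $r_C$ by the constant $1$.

We would like to draw $M_i$ from $\sigma_{w_i(z)}$, but this measure can take negative values when a piece is too large. Call $U\subseteq W$ \emph{balanced for $i$} if no piece contains more than $3kN/a$ vertices of $U\cap W_i$. This condition depends only on $z_U$.

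\begin{definition}[The distributions $\cD^\yes_a$ and $\cD^\no_a$]\label{def:dist}
Draw $z$. Then, independently for each player $i$, draw a uniformly random subset $U\subseteq W$. If $U$ is balanced for $i$, draw $M_i$ from the measure $\sigma$ with weights $2^kw_{i,e}(z)\one[e\subseteq U]$. Otherwise set $M_i=\emptyset$.
\end{definition}

When $U$ is balanced, the total weight at a vertex is at most $2^k\gamma B(3k)^{k-1}\le2^{-k}$. So Lemma~\ref{lem:shearer} shows that this is a valid definition.

If $W$ itself is balanced for $i$, then so is every $U$. A matching $L$ lies inside $U$ with probability $2^{-k|L|}$, so \eqref{eq:moments} gives
\begin{equation}\label{eq:balanced}
W\text{ balanced for }i\quad\Longrightarrow\quad\text{given $z$, the law of $M_i$ is }\sigma_{w_i(z)}.
\end{equation}
For $a=1$, the set $W$ is always balanced.

\subsection{The values at $a=1$}

\begin{lemma}\label{lem:values}
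If the constant $T$ is large enough, then the following hold with probability $1-o(1)$. An instance from $\cD^\yes_1$ has value at least $c-\eps$, and has value $1$ if $c=1$. An instance from $\cD^\no_1$ has $(1+o(1))K\gamma N$ constraints and value at most $s+\eps$.
\end{lemma}

\begin{proof}
In the yes case, with probability $1-o(1)$ the empirical distribution of $x$ on each cloud is within $o(1)$ of the corresponding $\mu_v$. Fix such an $x$. The total weight of $E_i$ is $(1+o(1))\gamma N$, and the edges satisfied by $x$ have total weight $(\E_{\nu_C}f_C+o(1))\gamma N$, where $C=C(i)$. By Lemma~\ref{lem:shearer} and Chebyshev's inequality, $x$ satisfies a $c-o(1)$ fraction of the constraints. If $c=1$, then $x$ satisfies every edge of positive weight.

In the no case, all weights equal $\gamma N^{1-k}$, and Chebyshev's inequality gives the number of constraints. Fix $\tau:W\to\Sigma$, and let $X$ count the constraints that it satisfies. Give each $v\in V$ the $\tau$-value of an independent uniform vertex of its cloud. This random assignment satisfies at most an $s$ fraction of $\cI$ in expectation, so $\E X\le sK\gamma N$. Put $t=\eps/2\le1/2$. By Lemma~\ref{lem:shearer} and the independence of the players,
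\[ \Pr[X\ge(s+t)K\gamma N]\le\exp\big(K\gamma N(ts-(s+t)\ln(1+t))\big)\le\exp(-K\gamma Nt^2/4). \]
Choose $T$ so that $K\gamma t^2/4\ge|V|\ln|\Sigma|+1$, and take a union bound over the $|\Sigma|^{|V|N}$ assignments.
\end{proof}

\section{Lower bound for every CSP (Theorem~\ref{thm:main})}\label{sec:lb}

The theorem will follow from a statement that does not mention algorithms.

\begin{proposition}\label{prop:main}
There is a constant $\kappa>0$ such that the following holds for large $n$, with $b:=\kappa(n/\log n)^{1/3}$. If $P(M_1,\dots,M_K)$ takes values in $[0,1]$ and $\|P\|_\otimes\le2^b$, then
\[ \big|\E_{\cD^\yes_1}P-\E_{\cD^\no_1}P\big|\le1/4. \]
\end{proposition}

\subsection{Methodology}

Splitting the vertices into $a$ hidden pieces multiplies the probability of a configuration of edges by $a$ for each independent cycle in it. The planted assignment $x$ affects only configurations that contain a cycle. We show that $\E_{\cD^\yes_a}P-\E_{\cD^\no_a}P$ is close to a polynomial in $a$ of degree $O(b)$, for all $a$ up to about $n/(b\log n)$. Its constant term comes from acyclic configurations, so it is zero. A bounded polynomial of low degree cannot change much between $a=0$ and $a=1$, and the proposition follows.

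Several parts of this plan come from earlier work. Building instances from an LP solution follows \cite{Yos11,FMW26a}. Interpolating in the number of pieces comes from the collision lower bound \cite{AS04} and from small-range distributions \cite{Zha12}. It was applied to unions of random graphs in the query lower bound for expansion in \cite{ACL11}. Approximating a two-party quantum protocol by a polynomial, with an error small enough to survive the $2^b$ terms, is Razborov's method \cite{Raz03}; see also \cite{She11}.

The difficulty here is that each of $K$ players may compute an arbitrary function of a whole matching. Two ideas deal with this. First, a player's input depends on only a random half of the hidden states. This lets us discard the high-degree parts of the players' functions one player at a time (\S\ref{sec:truncate}). Second, Shearer's measure makes the remaining low-degree parts exactly polynomial in $a$ (\S\ref{sec:poly}), after a small correction for large pieces (\S\ref{sec:signed}).

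\subsection{Discarding the high degrees}\label{sec:truncate}

Call a function $g(z)$ \emph{diluted} if $g(z)=\E_U[g_U(z_U)]$, where $U$ is a uniformly random subset of $W$ and $|g_U|\le1$ for all $U$.

\begin{lemma}\label{lem:truncate}
For every $K$ and $b\ge1$ there are integers $d_1,\dots,d_K\ge b$, with $q:=\sum_id_i=O_K(b)$, such that the following holds on every finite product space. For all diluted functions $g_1,\dots,g_K$,
\[ \Big|\E\prod_ig_i-\E\prod_ig_i^{\le d_i}\Big|\le K2^{-2b}. \]
\end{lemma}

\begin{proof}
If $g$ is diluted, then $g^{=R}=\E_U[\one[R\subseteq U]\,g_U^{=R}]$. By Cauchy--Schwarz,
\[ \|g^{=R}\|_2^2\le2^{-|R|}\,\E_U\|g_U^{=R}\|_2^2. \]
Summing over $|R|>d$ gives $\|g^{>d}\|_2\le2^{-d/2}$. Also $|g|\le1$.

Let $\Gamma:=\Gamma_{2K}$ be the constant of Theorem~\ref{thm:bourgain}. Define
\[ d_i:=\big\lceil4b+2(d_1+\dots+d_{i-1})\log_2\Gamma\big\rceil, \]
so that $q=O_K(b)$. We have the telescoping identity
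\[ \prod_ig_i-\prod_ig_i^{\le d_i}=\sum_{i=1}^K\Big(\prod_{j<i}g_j^{\le d_j}\Big)\,g_i^{>d_i}\,\Big(\prod_{j>i}g_j\Big). \]
By H\"older's inequality, the $L^1$ norm of the $i$-th term is at most
\[ \|g_i^{>d_i}\|_2\prod_{j<i}\|g_j^{\le d_j}\|_{2K}\le2^{-d_i/2}\,\Gamma^{d_1+\dots+d_{i-1}}\le2^{-2b}.\qedhere \]
\end{proof}

\subsection{Passing to the signed measure}\label{sec:signed}

Fix a product function $\prod_if_i(M_i)$. For a given $a$, and in either the yes or the no case, define
\[ g_i(z):=\E[f_i(M_i)\mid z],\qquad G_i(z):=\sum_Mf_i(M)\,\sigma_{w_i(z)}(M). \]
The first expectation refers to Definition~\ref{def:dist}. Given $U$, the law of $M_i$ depends only on $z_U$, so $g_i$ is diluted. The function $G_i$ has a simpler algebraic form, but it can be very large when $W$ is not balanced. The next lemma shows that this has little effect.

\begin{lemma}\label{lem:signed}
If $ae^{-N/a}\le1$, then $\|G_i-g_i\|_1\le4ae^{-N/a}$.
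\end{lemma}

\begin{proof}
We drop the index $i$ from the weights. Call a piece \emph{large} if it contains more than $3kN/a$ vertices of $W_i$. If no piece is large, then $G_i=g_i$ by \eqref{eq:balanced}.

For $j\in[a]$, let $H_j:=\sum_L2^{|L|}w(L)\ge1$, summed over the matchings $L\subseteq E_i$ inside piece $j$. By Lemma~\ref{lem:shearer}, the measure $\sigma_{w(z)}$ is a product over the pieces. A piece that is not large contributes a probability distribution, and piece $j$ always contributes total variation at most $H_j$. So $|G_i|$ is at most the product of $H_j$ over the large pieces. Since $|g_i|\le1$,
\begin{equation}\label{eq:largesum}
|G_i-g_i|\le2\sum_{\emptyset\ne J\subseteq[a]}\ \prod_{j\in J}\one[\text{piece $j$ is large}]\,H_j.
\end{equation}

Fix $J$ of size $\ell$, and let $m_J$ be the number of vertices $u\in W_i$ with $h_u\in J$. The term for $J$ in \eqref{eq:largesum} is at most
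\[ 2^{m_J-3k\ell N/a}\sum_{\text{matchings }L\subseteq E_i}\ \prod_{e\in L}2w_e\,\one[e\text{ lies in a piece indexed by }J]. \]
For fixed $L$, the expectation factors over the edges of $L$ and the uncovered vertices. An edge lies in a piece indexed by $J$ with probability $\ell a^{-k}$, and $\E\,r_C=1$. So each edge contributes $2^{k+1}\gamma N^{1-k}\ell/a$, including its share $2^k$ of $2^{m_J}$. Each of the at most $kN$ uncovered vertices contributes $1+\ell/a$. There are $N^k$ edges, so summing over $L$ bounds the expectation of the term for $J$ by
\[ \exp\Big(\big(2^{k+1}\gamma+k-3k\ln2\big)\frac{\ell N}a\Big)\le e^{-\ell N/a}. \]
Here we used $2^{k+1}\gamma\le1$ and $k\ge2$. Summing over $J$ gives $\|G_i-g_i\|_1\le2\big((1+e^{-N/a})^a-1\big)\le4ae^{-N/a}$.
\end{proof}

\subsection{The low degrees are polynomial in the number of pieces}\label{sec:poly}

\begin{lemma}\label{lem:poly}
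Fix $f_1,\dots,f_K$ and $d_1,\dots,d_K$, and let $q=\sum_id_i$. There are polynomials $Q^\yes$ and $Q^\no$ of degree at most $q$, with $Q^\yes(0)=Q^\no(0)$, such that for every $a\in[N]$ the quantity $\E_z\prod_iG_i^{\le d_i}$ equals $Q^\yes(a)$ in the yes case and $Q^\no(a)$ in the no case.
\end{lemma}

\begin{proof}
Call a coefficient \emph{universal} if it depends neither on $a$ nor on the case. By the definition of $\sigma_w$ and \eqref{eq:weights}, $G_i$ is a linear combination, with universal coefficients, of the products $\prod_{e\in L}\rho_{i,e}$ over matchings $L\subseteq E_i$.

For a nonempty subset $F$ of an edge $e\in E_i$, put
\[ \rho_{i,F}:=\E[\rho_{i,e}\mid z_F]=a^{|F|-1}\,\one[h\text{ is constant on }F]\cdot r_{i,F}(x_F). \]
In the yes case $r_{i,F}:=\E[r_{C(i)}(x_e)\mid x_F]$, and in the no case $r_{i,F}:=1$. Put $\rho_{i,\emptyset}:=\E\rho_{i,e}=1$. The edges of a matching are disjoint, so for every $R\subseteq W$,
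\[ \E\Big[\prod_{e\in L}\rho_{i,e}\,\Big|\,z_R\Big]=\prod_{e\in L}\rho_{i,e\cap R}. \]
By \eqref{eq:es}, $G_i^{\le d_i}$ is therefore a linear combination, with universal coefficients, of products of functions $\rho_{i,F}$ whose sets $F$ have total size at most $d_i$. Multiplying over the players, it suffices to consider one product
\[ \rho_{i_1,F_1}\cdots\rho_{i_m,F_m},\qquad F_1,\dots,F_m\ne\emptyset,\qquad\sum_t|F_t|\le q. \]

Consider the bipartite incidence graph between the indices $t\in[m]$ and the $v$ vertices of $\bigcup_tF_t$. Let $\omega$ be its number of connected components. The function $h$ is constant on every $F_t$ exactly when it is constant on every component, which has probability $a^{\omega-v}$. Since $h$ and $x$ are independent,
\begin{equation}\label{eq:cycle}
\E\prod_t\rho_{i_t,F_t}=a^\beta\cdot\E\prod_tr_{i_t,F_t}(x_{F_t}),\qquad\beta:=\sum_t|F_t|-m-v+\omega.
\end{equation}
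The exponent $\beta$ is the cycle rank of the incidence graph, so $0\le\beta\le q$. The expectation on the right does not depend on $a$. Thus \eqref{eq:cycle} is a monomial in $a$ of degree at most $q$.

It remains to compare the two cases when $\beta=0$. Then the incidence graph is a forest, so some $F_t$ shares at most one vertex with the union of the other sets. Average over the remaining vertices of this $F_t$. The factor $r_{i_t,F_t}$ becomes $1$, because $r_C$ has conditional expectation $1$ given any single coordinate. By induction on $m$, the expectation in \eqref{eq:cycle} is $1$ in the yes case, as it is in the no case.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Take $d_1,\dots,d_K$ and $q=O(b)$ from Lemma~\ref{lem:truncate}, and set
\[ A:=\lfloor N/(6q\ln n)\rfloor. \]
Fix a product function $\prod_if_i$, an integer $a\in[A]$, and either case. The matchings are independent given $z$, so $\E_{\cD_a}\prod_if_i=\E_z\prod_ig_i$. By Lemma~\ref{lem:truncate}, this is within $K2^{-2b}$ of $\E_z\prod_ig_i^{\le d_i}$.

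By Lemma~\ref{lem:signed}, $\|G_i-g_i\|_1\le\eta:=4n^{1-6q}$. For large $n$, every possible hidden state has probability at least $n^{-2}$. So \eqref{eq:crude} gives
\[ \|g_i^{\le d_i}\|_\infty\le n^{4d_i},\qquad\|G_i^{\le d_i}-g_i^{\le d_i}\|_\infty\le n^{4d_i}\eta. \]
Hence $\prod_ig_i^{\le d_i}$ and $\prod_iG_i^{\le d_i}$ differ pointwise by at most $K2^Kn^{4q}\eta$. Since $q\ge b$, this is at most $2^{-2b}$ for large $n$. Altogether, $\E_{\cD_a}\prod_if_i$ is within $(K+1)2^{-2b}$ of the value at $a$ of the polynomial from Lemma~\ref{lem:poly}.

Now write $P=\sum_t\lambda_tF_t$ with product functions $F_t$ and $\sum_t|\lambda_t|\le2^{b+1}$. Let $Q$ be the real part of $\sum_t\lambda_t(Q_t^\yes-Q_t^\no)$, where $Q_t^\yes$ and $Q_t^\no$ are the polynomials for $F_t$. Then $\deg Q\le q$ and $Q(0)=0$. For every $a\in[A]$,
\begin{equation}\label{eq:approx}
\big|\E_{\cD_a^\yes}P-\E_{\cD_a^\no}P-Q(a)\big|\le4(K+1)2^{-b}=o(1).
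\end{equation}
As $P$ takes values in $[0,1]$, we get $|Q(a)|\le2$ for all $a\in[A]$.

We have $q^2/A=O(b^3\log n/n)=O(\kappa^3)$. Choose $\kappa$ so that $q^2/A\le1/40$. Let $\Lambda$ be the maximum of $|Q|$ on the real interval $[0,A]$. Markov's inequality for polynomials gives $|Q'|\le2q^2\Lambda/A\le\Lambda/20$ on this interval. Every point of the interval is within distance $1$ of $[A]$, so $\Lambda\le2+\Lambda/20$, and thus $\Lambda\le4$. It follows that $|Q(1)|=|Q(1)-Q(0)|\le1/5$. Taking $a=1$ in \eqref{eq:approx} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P$ be the acceptance probability of the algorithm on the stream $M_1,\dots,M_K$. By Lemma~\ref{lem:values}, its expectations under $\cD_1^\yes$ and $\cD_1^\no$ differ by at least $1/3-o(1)$. Proposition~\ref{prop:main} and Lemma~\ref{lem:norm} then give $2S(pK+1)>\kappa(n/\log n)^{1/3}$.
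\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Let $\alpha=\aLP(\cF)+\eps\le1$. Choose $\cI$ with $s<\alpha c$, and then $\eps'>0$ with $s+\eps'<\alpha(c-\eps')$. An $\alpha$-approximation distinguishes value at least $c-\eps'$ from value at most $s+\eps'$, so Theorem~\ref{thm:main} applies. Theorem~\ref{thm:fmw} supplies the matching algorithm.
\end{proof}

\begin{remark}
For $\mcut$, one can take $\cI$ to be the complete graph on $t$ vertices, with every $\nu_C$ uniform on $\{01,10\}$. Then $c=1$ and $s\le\frac t{2(t-1)}$. So Theorem~\ref{thm:main} applies to distinguishing bipartite graphs from graphs of $\mcut$ value at most $1/2+\eps$. Replacing each edge by two opposite arcs halves the value and gives the gap $1/2$ versus $1/4+\eps/2$ for $\mdcut$.
\end{remark}

\section{Lower bound for quantum queries (Theorem~\ref{thm:query})}\label{sec:query}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
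On the instances of \S\ref{sec:construction}, the answer to a query $u$ is determined by a tuple $\mathbf e=(e_1,\dots,e_K)$. Here $e_i$ is the edge of $M_i$ that contains $u$, or a blank if there is none. The oracle unitary is therefore
\[ \sum_{u,\mathbf e}\Big(\prod_{i=1}^K\one[\text{the edge of $M_i$ at $u$ is }e_i]\Big)\,O_{u,\mathbf e}, \]
where $O_{u,\mathbf e}$ projects the query register onto $u$ and adds the answer to the answer register. There are $n^{O(1)}$ terms. Each $O_{u,\mathbf e}$ is independent of the input and has norm at most $1$.

Substitute this sum for all $2t$ occurrences of the oracle or its adjoint in the acceptance probability $P$ of a $t$-query algorithm. This gives $\|P\|_\otimes\le n^{O(t)}$. By Proposition~\ref{prop:main} and Lemma~\ref{lem:values}, a correct algorithm has $t\log n=\Omega((n/\log n)^{1/3})$.

For bipartiteness, use the $\mcut$ instances in the remark above, with no-case value at most $2/3$, and merge parallel edges. The graphs have degree at most $K$, and the adjacency list of $u$ is still determined by $\mathbf e$. In the yes case the graph is bipartite. In the no case the expected number of pairs of parallel edges is $O(1)$. So, with probability $1-o(1)$, one must delete $\Omega(n)$ edges to make the graph bipartite.
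\end{proof}

\section{Linear lower bound for pairwise independent solutions (Theorem~\ref{thm:linear})}\label{sec:linear}

For this theorem we need only $a=1$. We condition on a sparse hypergraph that contains all the matchings. The low-degree parts then agree exactly in the two cases.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Carry out the construction of \S\ref{sec:construction} with the pairwise independent solution. Independently for each player, draw a matching $M_i^+\subseteq E_i$ from the measure $\sigma$ with constant weight $w^+:=2^kB\gamma N^{1-k}$. This is a probability distribution by Lemma~\ref{lem:shearer}. Draw $x$ independently. Form $M_i$ by keeping each $e\in M_i^+$ independently, with probability $2^{-k}r_{C(i)}(x_e)/B$ in the yes case and $2^{-k}/B$ in the no case. By \eqref{eq:moments} and \eqref{eq:balanced}, this produces exactly $\cD_1^\yes$ and $\cD_1^\no$.

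Regard the edges of different players as distinct. We claim that there is a constant $\delta>0$ such that, with probability $1-o(1)$,
\begin{equation}\label{eq:expand}
\text{for }1\le t\le\delta N,\text{ any $t$ edges of }M_1^+,\dots,M_K^+\text{ cover more than }(k-\tfrac32)t\text{ vertices.}
\end{equation}
Any $t$ given edges are all present with probability at most $(w^+)^t$. With $v=\lfloor(k-\frac32)t\rfloor$, the probability of a violation of size $t$ is therefore at most
\[ \binom nv\binom{Kv^k}t(w^+)^t\le\Big(O(1)\cdot(N/t)^{k-3/2}(t/N)^{k-1}\Big)^t=\Big(O(1)\sqrt{t/N}\Big)^t. \]
For small $\delta$, the sum over $t\le\delta N$ is $o(1)$, which proves the claim.

Fix matchings $M_i^+$ that satisfy \eqref{eq:expand}. All expectations below are conditional on them. Choose $b=\Theta(n)$ so that the total degree $q$ in Lemma~\ref{lem:truncate} is at most $\delta N$. Fix a product function $\prod_if_i$. Let $g_i(x):=\E[f_i(M_i)\mid x]$ in the yes case, and let $\bar f_i:=\E f_i(M_i)$ in the no case.

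The function $g_i$ is diluted. Indeed, the edges of $M_i^+$ are disjoint, so we can form $M_i$ by choosing a uniform subset $U$ and keeping each $e\subseteq U$ with probability $r_{C(i)}(x_e)/B$.

Write $r_e:=r_{C(i)}(x_e)$ for $e\in M_i^+$. The function $g_i$ is multi-affine in the numbers $r_e$, and it equals $\bar f_i$ when they are all $1$. By pairwise independence,
\[ r_e=1+\sum_{F\subseteq e,\ |F|\ge3}r_e^{=F}. \]
Since the edges are disjoint, a product $\prod_er_e^{=F_e}$ over edges of $M_i^+$ is its own Efron--Stein component for the set $\bigcup_eF_e$. Hence $\prod_ig_i^{\le d_i}$ equals $\prod_i\bar f_i$ plus a linear combination of products $\prod_er_e^{=F_e}$. Each of these runs over some $t$ edges, with $1\le t\le q$ and all $|F_e|\ge3$.

Such a product has expectation $0$ if some vertex lies in exactly one $F_e$. If there were no such vertex, the $t$ edges would cover at most
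\[ \sum_e\big(k-|F_e|\big)+\frac12\sum_e|F_e|\le\big(k-\tfrac32\big)t \]
vertices, contrary to \eqref{eq:expand}. So $\E\prod_ig_i^{\le d_i}=\prod_i\bar f_i$.

By Lemma~\ref{lem:truncate}, the yes and no expectations of a product function differ by at most $K2^{-2b}$. For $P$ with $\|P\|_\otimes\le2^b$, they differ by at most $K2^{-b}$. Averaging over the $M_i^+$ shows that a $[0,1]$-valued $P$ of this norm has advantage $o(1)$. Lemmas~\ref{lem:norm} and~\ref{lem:values} now give $pS=\Omega(n)$.

For \textsc{Max-E3Lin}, let $\cI$ consist of the two equations $x+y+z=0$ and $x+y+z=1$ over $\mathbb F_2$. Let each $\nu_C$ be uniform on the solutions of $C$. For \textsc{Max-E3Sat}, let $\cI$ consist of all eight clauses on three variables. Let each $\nu_C$ be uniform on the assignments that make an odd number of the literals of $C$ true. These solutions are pairwise independent and have value $1$, while $\val_\cI$ is $1/2$ and $7/8$, respectively.
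\end{proof}

\end{document}
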